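\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,slashed,fullpage,hyperref}
\newcommand{\tp}{\tau_+}\newcommand{\tm}{\tau_-}\newcommand{\tz}{\tau_0}
\newcommand{\uL}{\underline{L}}\newcommand{\ual}{\underline{\alpha}}
\newcommand{\Lie}{\mathcal{L}}\newcommand{\LieC}{\mathcal{L}^{\mathbb{C}}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\Sh}{\mathcal{S}}\newcommand{\fA}{\mathfrak{A}}\newcommand{\fh}{\mathfrak{h}}
\newcommand{\hatt}{\hat t}\newcommand{\hr}{\hat r}\newcommand{\R}{\mathbb{R}}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\dv}{\operatorname{div}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
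\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\title{Large Data Decay for Charged Scalar Fields in an Asymptotically Flat Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove global existence and peeling estimates for the massless Maxwell-Klein-Gordon
system on time-dependent metrics which approach the Minkowski metric at an arbitrarily slow
polynomial rate. The data, the charge and the metric perturbation may all be large. This
removes both smallness hypotheses from the stability theorem of Kauffman \cite{K}. In
Minkowski space it also improves the large data decay rates of Wei, Yang and Yu \cite{WYY}
near the light cone. The main tool is a conformal rescaling, chosen according to the size of
the data, in which the energy of every unit ball is eventually small and the time slices
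expand.
\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{The Maxwell-Klein-Gordon System}
Let $g$ be a Lorentzian metric on $[0,\infty)\times\R^3$ and let $A$ be a real one-form. Put
$D=\nabla+iA$ and $F=dA$. We study the system
\begin{equation}\label{MKG}
\Box\phi:=D^\alpha D_\alpha\phi=0,\qquad
\nabla^\beta F_{\alpha\beta}=J_\alpha:=\Im(\phi\overline{D_\alpha\phi})
\end{equation}
for $A$ and a complex function $\phi$. Solutions which differ by a gauge transformation are
identified.

In Minkowski space, large solutions are global by the work of Eardley and Moncrief \cite{EM}
and of Klainerman and Machedon \cite{KM}. Chru\'sciel and Shatah \cite{CS} proved global
existence for Yang-Mills fields on globally hyperbolic manifolds. These theorems give no
decay. Following Shu \cite{Shu}, Lindblad and Sterbenz \cite{LS} proved peeling estimates for
small data with nonzero charge; see also \cite{BMS}. Yang \cite{Y} allowed a large Maxwell
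field. Yang and Yu \cite{YY} treated general large data with energy weight
$r^{6+\epsilon}$, and Wei, Yang and Yu \cite{WYY} lowered the weight to the almost scale
invariant $r^{1+\epsilon}$, with decay rates which are not sharp near the light cone. The
last two papers use a conformal compactification of Minkowski space.

On radiating curved backgrounds the closest result is that of Kauffman \cite{K}. It gives
peeling estimates when both the data and the metric perturbation are small, and it was used
by Kauffman and Lindblad \cite{KL} for the system coupled to gravity. We know of no large
data decay theorem on such backgrounds. The metric does not extend smoothly to the conformal
boundary, and its light cones are not under control over long distances. Our proof uses
light cones only in small regions.

\subsection{The Background Spacetime}
Let $m$ be the Minkowski metric, and set
\[
r=|x|,\quad u=t-r,\quad v=t+r,\quad \tm=\langle u\rangle,\quad\tp=\langle v\rangle,
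\quad\tz=\tm/\tp .
\]
The null frame consists of $L=\partial_t+\partial_r$, $\uL=\partial_t-\partial_r$ and
orthonormal fields $e_1,e_2$ tangent to the spheres. The letter $Z$ denotes any of the fields
$\partial_\alpha$, $\Omega_{ij}$, $\Omega_{0i}$, $S=x^\alpha\partial_\alpha$, and $I$ indexes
a word in these fields.

We assume that $g=m+h$ is smooth, that $dt$ is timelike, and that for some $\beta>0$, some
integer $k\geq2$ and some finite constant $C_g$,
\begin{equation}\label{Met}
|\Lie_Z^Ih|+\tz^{-1/2}\sum_A|(\Lie_Z^Ih)(L,e_A)|+\tz^{-1}|(\Lie_Z^Ih)(L,L)|
\leq C_g\,\tp^{-\beta},\qquad |I|\leq k+2 .
\end{equation}
The constant $C_g$ need not be small, and no coordinate condition is imposed.

This class contains the metrics of \cite{K}, once they are written in the coordinates
$(t,r^*\omega)$ adapted to the mass which are used there and in \cite{L}. Indeed, the
pointwise hypotheses of \cite{K}, together with the comparison of the mass term with the flat
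metric in \cite[Section 2.3]{K}, give for $|I|\leq5$
\[
|\Lie_Z^Ih|\lesssim\tp^{-1+\delta},\qquad
|(\Lie_Z^Ih)(L,L)|+|(\Lie_Z^Ih)(L,e_A)|\lesssim\tz^\gamma\tp^{-1+\delta}
\leq\tz\tp^{\delta-\gamma}.
\]
Here $\gamma<1$, and $\gamma-\delta>\max(\frac12,2s-1)$ for the decay exponent $s$ of that
paper. So \eqref{Met} holds with $k=3$ and $\beta=\gamma-\delta$.

\subsection{The Charge and the Weights}
Fix a smooth function $\chi$ with $\chi(y)=0$ for $y\leq1$ and $\chi(y)=1$ for $y\geq2$. As in
\cite{LS}, for a real number $q$ we subtract a Coulomb tail:
\[
F^0=\frac{q}{4\pi}\frac{\chi(r-t)}{r^2}\,dt\wedge dr,\qquad F^1=F-F^0 .
\]
We consider smooth data at $t=0$ satisfying the Gauss constraint, such that for some $q$ and
some $s_0>\frac12$ the following norm is finite:
\begin{equation}\label{Data}
\cN^2=q^2+\int_{\R^3}\Big(\langle r\rangle^{2s_0-2}|\phi|^2+\sum_{j\leq k}
\langle r\rangle^{2s_0+2j}\big(|D_x^jD\phi|^2+|\partial_x^jF^1|^2\big)\Big)\,dx .
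\end{equation}
The null components of a two-form $G$ are
$\alpha_A=G(L,e_A)$, $\ual_A=G(\uL,e_A)$, $\rho=\frac12G(\uL,L)$ and $\sigma=G(e_1,e_2)$.
We write $\slashed D$ for the derivatives $D_{e_A}$, and
\[
\phi_I=D_Z^I\phi,\qquad F_I=\Lie_Z^IF^1 .
\]

\subsection{The Main Theorem}
\begin{Theorem}\label{Main}
Assume \eqref{Met} and $\cN<\infty$, and let
$\frac12<s<\min\{s_0,\frac{1+\beta}2,1\}$. Then \eqref{MKG} has a unique global smooth
solution with the given data. For $|I|\leq k-2$,
\begin{subequations}\label{Peel}
\begin{align}
|\alpha[F_I]|+\big|r^{-1}D_L(r\phi_I)\big|\mathbf 1_{r\geq\tp/4}
+|D_L\phi_I|\mathbf 1_{r<\tp/4}&\leq C\cN\,\tp^{-3/2-s},\\
|\ual[F_I]|+|D_{\uL}\phi_I|&\leq C\cN\,\tp^{-1}\tm^{-1/2-s},\\
|\rho[F_I]|+|\sigma[F_I]|+|\slashed D\phi_I|&\leq C\cN\,\tp^{-1-s}\tm^{-1/2},\\
|\phi_I|&\leq C\cN\,\tp^{-1}\tm^{1/2-s}.
\end{align}
\end{subequations}
If $k\geq3$, then also
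\begin{equation}\label{Peel2}
|\slashed D\phi|+|\sigma[F]|\leq C\cN\,\tp^{-2}\tm^{1/2-s},
\end{equation}
and if moreover $\beta>\frac12$, then $\rho[F^1]$ obeys \eqref{Peel2} as well. The constant
$C$ depends only on $g,k,s,s_0$ and an upper bound for $\cN$.
\end{Theorem}

\begin{Remark}
The data of \cite[Theorem 1.1]{K} have $\cN\lesssim\varepsilon$ by
\cite[Section 7.1]{K}. Since $\rho[F^0]=O(|q|\tp^{-2})$ is the only nonzero component of
$F^0$, the case $k=3$ contains every estimate of that theorem. We have dropped the smallness
of the data, the smallness of the metric, and the $L^2$ hypotheses on the metric. The
requirements $k\geq11$ and $s_0>1$ are replaced by $k\geq3$ and $s_0>\frac12$.
\end{Remark}

\begin{Remark}
For $g=m$, $k=2$ and $\frac12<s_0<1$, the third theorem of \cite{WYY} gives
$|\ual|+|D_{\uL}\phi|\lesssim\tm^{-2-\epsilon}\tp^{1/2-s_0+\epsilon}$. Its authors note that
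this is not sharp and defer the sharp rate to later work. Along outgoing cones
\eqref{Peel} gives the linear rate $\tp^{-1}$, and it improves their rates for
$\alpha,\rho,\sigma$ and $\slashed D\phi$ there too. On the other hand, their bound for $\phi$
itself reaches $s=s_0$, which ours does not. We make no claim about the Einstein equations
or about stationary metrics, which \eqref{Met} excludes unless $h=0$.
\end{Remark}

The proof is arranged as follows. Section 2 introduces a family of conformal metrics,
indexed by $\lambda\geq1$, and the norms we use.

Section 3 is local. It bounds the null forms in the differentiated system linearly in the
first order energy. The estimate is of the type introduced in \cite{KM93}. We combine the
Kirchhoff formula in the radial gauge, as in \cite{EM,CS,KR07}, with the idea of playing a
representation formula for one factor against the energy flux of the other, as in
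\cite{KR05}.

Section 4 proves the fractional Morawetz estimate of \cite{LS,K} in a form suited to large
data. The nonlinear terms cancel for the undifferentiated fields, as in \cite{Y2}.

Section 5 contains the main new step. For large $\lambda$, the weighted energy makes the
solution small in every unit ball of the rescaled spacetime. The rescaled slices expand, so
the linear terms of top order have a favorable sign. Consequently the first derivatives, at
the scale of these balls, grow at most like $\tp^\eta$, with $\eta$ as small as we please.

Section 6 gives Sobolev estimates. Section 7 proves Theorem \ref{Main} by induction on the
number of vector fields, using the commutator estimates of Section 8. The slow growth is
absorbed there by a small loss in the exponent $s$. Section 9 collects elementary
inequalities.

\section{Notation and Preliminary Identities}
\subsection{General Notation}
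Fix exponents
\begin{equation}\label{exps}
\min\{s_0-\tfrac12,\tfrac\beta2,\tfrac12\}>a_0>a_1>\dots>a_k=s-\tfrac12>0 .
\end{equation}
Implicit constants may depend on $g$, on these exponents and on an upper bound for $\cN$.
They may depend on $\lambda$ unless we say otherwise. The letter $c$ denotes a small positive
constant which may change from line to line.

For a complex function $\psi$ and a closed two-form $G$, let
$J[\psi]=\Im(\psi\overline{D\psi})$, $j[G]_\alpha=\nabla^\beta G_{\alpha\beta}$, and
\[
Q[\psi]_{\alpha\beta}=\Re(D_\alpha\psi\overline{D_\beta\psi})
-\tfrac12g_{\alpha\beta}D^\gamma\psi\overline{D_\gamma\psi},\qquad
Q[G]_{\alpha\beta}=G_{\alpha\gamma}G_\beta{}^\gamma
-\tfrac14g_{\alpha\beta}G_{\gamma\delta}G^{\gamma\delta}.
\]
Since $[D_\alpha,D_\beta]\psi=iF_{\alpha\beta}\psi$, we have
\begin{equation}\label{divQ}
\nabla^\alpha Q[\psi]_{\alpha\beta}=\Re(\Box\psi\overline{D_\beta\psi})
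+F_{\beta\alpha}J[\psi]^\alpha,\qquad
\nabla^\alpha Q[G]_{\alpha\beta}=-G_{\beta\alpha}j[G]^\alpha .
\end{equation}
With $\LieC_Z=\Lie_Z+iA(Z)$ we also have
\begin{equation}\label{LieD}
\LieC_ZD\psi=DD_Z\psi+iF(Z,\cdot)\psi .
\end{equation}

\subsection{Modified Coordinates}
For $\lambda\geq1$ define
\[
b(y)=(\lambda^2+y^2)^{1/2}-\lambda+\lambda^{-2a_0},\qquad
\hat y=\int_0^y\frac{dz}{b(z)} .
\]
For $\lambda=1$ this is $b=\langle y\rangle$. Uniformly in $\lambda$,
\begin{equation}\label{bprop}
|b'|\leq1,\qquad b^{j-1}|b^{(j)}|\leq C_j,\qquad
b(y)\leq2\lambda^{-2a_0}\langle y\rangle^{1+2a_0}.
\end{equation}
The last bound follows from $(\lambda^2+y^2)^{1/2}-\lambda\leq\min(|y|,y^2/\lambda)$. Put
\[
\hatt=\tfrac12(\hat v+\hat u),\quad \hr=\tfrac12(\hat v-\hat u),\quad
\Lambda^2=b(u)b(v),\quad R=r/\Lambda,\quad\Sigma_T=\{\hatt=T\}.
\]
Then
\[
\hat m:=\Lambda^{-2}m=-d\hatt^{\,2}+d\hr^2+R^2d\omega^2 ,
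\]
and $\hat L=b(v)L=\partial_{\hatt}+\partial_{\hr}$,
$\hat\uL=b(u)\uL=\partial_{\hatt}-\partial_{\hr}$, $\hat e_A=\Lambda e_A$ form a null frame for
$\hat m$. Since $\hat y=\operatorname{sgn}(y)\log\langle y\rangle+O_\lambda(1)$,
\[
\tp\approx e^{\hatt+\hr},\qquad\tm\approx e^{|\hatt-\hr|},\qquad
R\approx\tz^{-1/2}\ \text{ for }\hr\geq\tfrac12 ,
\]
and the functions $\hatt$ for two values of $\lambda$ differ by a bounded amount.

\begin{Lemma}\label{convex}
Let $f$ be smooth and even, with $f'$ concave on $[0,\infty)$. For $|u|\leq v$,
\[
\frac{f(v)-f(u)}{v-u}-\frac{f'(u)+f'(v)}2\geq0 .
\]
This applies to $f=b$, and to $f=\langle y\rangle^{1+2a}$ for $0\leq a\leq\frac12$.
\end{Lemma}
\begin{proof}
Concavity gives $f(v)-f(u)\geq\frac12(v-|u|)(f'(|u|)+f'(v))$. This is the claim if $u\geq0$.
If $u<0$, the claim follows from this and from $vf'(|u|)\geq|u|f'(v)$, which holds because
$f'(0)=0$. In both examples $f'''\leq0$ on $[0,\infty)$.
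\end{proof}

\begin{Lemma}\label{bddgeom}
Every point has a chart of fixed size, with time coordinate $\hatt$, in which
$\hat m=-d\hatt^{\,2}+\gamma$, $\gamma$ is Euclidean at the center, and the derivatives of
$\gamma$ and of $\log\Lambda$ are bounded. These bounds are uniform in $\lambda$. The second
fundamental form of $\Sigma_T$ for $\hat m$ is $\kappa\Pi$, where $\Pi$ is the projection onto
the spheres and $\kappa=\partial_{\hatt}\log R\geq0$.
\end{Lemma}
\begin{proof}
Suppose $\hr\geq\frac12$. Since $|b'|\leq1$, we have $r\gtrsim b(u)+b(v)$, so $R\gtrsim1$.
Moreover
\[
\hat L\log R=b(v)/r-b'(v),\qquad\hat\uL\log R=-b(u)/r-b'(u).
\]
By \eqref{bprop}, all derivatives of $\log R$ and $\log\Lambda$ along $\hat L,\hat\uL$ are
bounded. We use $\hatt$, $\hr$, and angular coordinates multiplied by the value of $R$ at the
center.

Suppose $\hr\leq2$. Then $b$ is comparable to $b(t)$ on $[u,v]$. After a dilation by the value
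of $b(t)$ at the center, the map $y\mapsto\hat y$ becomes a function $f$ with $f'\approx1$ and
bounded derivatives. The functions $\Lambda^2$, $\hatt=\frac12(f(t+r)+f(t-r))$ and
$\hr\omega=\frac x{2r}(f(t+r)-f(t-r))$ are then smooth across $r=0$ with uniform bounds.

Finally, $\kappa$ is the expression in Lemma \ref{convex} with $f=b$.
\end{proof}

Set $\hat g=\Lambda^{-2}g$ and $\hat\phi=\Lambda\phi$. The pair $(\hat\phi,F)$ solves the
Maxwell equation in \eqref{MKG} for $\hat g$, together with
$\Box_{\hat g}\hat\phi=\mathsf c\hat\phi$, where
$\mathsf c=\Lambda^{-1}\Box_{\hat g}\Lambda$.

We divide $\Sigma_T$ into the \emph{shells} $\{n\leq\hr\leq n+1\}$, $n=0,1,\dots$. On each
shell $\tp$ and $\tm$ are comparable to constants. We give the shells the measure
$d\mu=\tz\,d\mathrm{vol}_{\hat m}$. Sobolev norms on a shell $\Sh$ refer to the metric
$d\hr^2+d\omega^2$ if $n\geq1$, and to $\hat m$ if $n=0$; the volume element is comparable to
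$d\mu$. Note that $d\mathrm{vol}_g\approx\tm\tp^3\,d\mu\,d\hatt$.

\subsection{Weighted Components and Lie Derivatives}
For a covariant tensor, $|\cdot|_*$ is the size of its components in the frame
$\tp L$, $\tm\uL$, $(\tp\tm)^{1/2}e_A$. This frame is comparable to $\hat L,\hat\uL,\hat e_A$.
The seminorm $|\cdot|_{*\cT}$ omits the $\uL$ component of a one-form and the $\ual$ components
of a two-form. Call $\{r\geq\tp/4\}$ the \emph{outer region}; in its complement $\tz\approx1$.
With $\epsilon=\tz^{1/2}+\tp^{-\beta}$, define
\begin{alignat*}{2}
\cB[G]&=\tz^{-1/2}|G|_*,&\qquad\cG[G]&=\tz^{-1/2}|G|_{*\cT}+\epsilon\cB[G],\\
\cB[\psi]&=\tp(|\psi|+|D\psi|_*),&\cG[\psi]&=\tp|r^{-1}D(r\psi)|_{*\cT}+\epsilon\cB[\psi].
\end{alignat*}
These formulas for $\cG$ are used in the outer region; elsewhere $\cG=\cB$. Thus $\cB$
measures all components, and $\cG\lesssim\cB$ measures the good ones. For $0<a\leq a_0$ put
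\[
\cW^a=\tp^a\cG+\tm^a\cB .
\]
Observe that $\tp^a\epsilon\lesssim\tm^a$. For the solution we write
\[
\cB_j=\sum_{|I|\leq j}(\cB[\phi_I]+\cB[F_I]),\qquad
p_j=(\tp\tm)^{1/2}\sum_{|I|\leq j}|\phi_I|,
\]
and define $\cG_j$, $\cW_j^a$ like $\cB_j$. The estimates \eqref{Peel} say that
$\cW^{a_k}_{k-2}\lesssim\cN$. A scalar source $f$ and a current $j$ are measured by
\[
\nn f_a=\tp^{2+a}\tm|f|,\qquad
\nn j_a=\tp^{3/2}\tm^{1/2}\big(\tp^a|j|_{*\cT}+\tm^a|j|_*\big).
\]

Let $\cO$ be the class of functions all of whose $Z$ derivatives, including the function
itself, are bounded.

\begin{Lemma}\label{frames}
In the outer region, each $Z$ is an $\cO$-linear combination of $\hat L,\hat\uL,R\hat e_A$, and
conversely. The commutator of $Z$ with a member of the frame $\hat L,\hat\uL,\hat e_A$ is an
$\cO$-linear combination of the frame. A coefficient linking two different blocks among
$\{\hat L\}$, $\{\hat\uL\}$, $\{\hat e_1,\hat e_2\}$ lies in $\tz^{1/2}\cO$.
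\end{Lemma}
\begin{proof}
The rotations are fields on the unit sphere, and
\begin{gather*}
\partial_t=\partial_v+\partial_u,\qquad
\partial_i=\omega_i(\partial_v-\partial_u)+r^{-1}\nabla_\omega\omega_i,\\
S=v\partial_v+u\partial_u,\qquad
\Omega_{0i}=\omega_i(v\partial_v-u\partial_u)+\tfrac tr\nabla_\omega\omega_i .
\end{gather*}
These formulas give the first assertion, since they can be solved for
$\partial_v,v\partial_v,\partial_u,u\partial_u$. The coefficients of $\partial_v$ do not depend
on $u$, and those of $\partial_u$ do not depend on $v$. The fields $\hat L,\hat\uL$ map $t/r$
and $1/r$ into $\tz\cO$. Finally $\hat e_A$ is $R^{-1}\approx\tz^{1/2}$ times a field on the
unit sphere, and $Z\log R\in\cO$. The commutator statements follow.
\end{proof}

Outside the outer region, the fields $Z$ and
$(1+t^2+r^2)^{1/2}\partial_\alpha$ are $\cO$-linear combinations of each other. We record four
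consequences.

First, a derivative along a unit vector of the charts in Lemma \ref{bddgeom} is controlled by
Lie derivatives along the $Z$. So \eqref{Met} gives, in those charts,
\begin{equation}\label{hsmall}
|\partial^j(\Lambda^{-2}\Lie_Z^Ih)|\lesssim\tp^{-\beta},\qquad j+|I|\leq k+2 .
\end{equation}
Since $\tp\gtrsim e^T$ on $\Sigma_T$, there is a $T_\lambda$ such that $\hat g$ is as close to
$\hat m$ as we wish on $\{\hatt\geq T_\lambda\}$. We will enlarge $T_\lambda$ finitely many
times.

Second, expanding $Z$ in the frame gives
\begin{equation}\label{iZ}
|G(Z,\cdot)|_*\lesssim\cB[G],\qquad|G(Z,\cdot)|_{*\cT}\lesssim\cG[G],\qquad
(\tp\tm)^{1/2}(|\psi|+|D_Z\psi|)\lesssim\cG[\psi].
\end{equation}
In particular $p_0\lesssim\cG_0$, and $p_i\lesssim\cG_{i-1}$ for $i\geq1$.

Third, let $w$ be one of the weighted components which make up $\cW^a[G]$ or $\cW^a[\psi]$. On
a shell we replace the weights by constants. Then, respectively,
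\begin{equation}\label{Zw}
|Zw|\lesssim\cW^a[G]+\sum_{Z'}\cW^a[\Lie_{Z'}G],\qquad
|D_Zw|\lesssim\cW^a[\psi]+\sum_{Z'}\cW^a[D_{Z'}\psi]+\cW^a[F]\,\tp|\psi| .
\end{equation}
For the second bound use \eqref{LieD}, \eqref{iZ} and $|d(Z\log r)|_*\lesssim\tz^{1/2}$ in the
outer region.

Fourth, the unit tangent vectors of a shell are bounded combinations of the $Z$.

\subsection{The Charge Contribution}
We have $|Zu|\lesssim\tm$. Hence Lemma \ref{frames} gives, for every $I$,
\begin{equation}\label{charge}
\cB[\Lie_Z^IF^0]\lesssim z:=|q|\,\tz^{1/2}\mathbf 1_{u\leq-1},\qquad
\tp^az\lesssim e^{-c\hatt}\,\tm^a .
\end{equation}
The second bound holds because $\tz\approx e^{-2\hatt}$ for $u\leq0$, and $a<\frac12$.

The Minkowski divergence of $F^0$ is a constant multiple of $q\chi'(r-t)r^{-2}du$. It and its
Lie derivatives contribute $O(|q|\tp^{a-1/2})$ to $\nn\cdot_a$. By \eqref{hsmall}, the
difference between the two divergences contributes $O(|q|\tp^{a-\beta})$. Therefore
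\begin{equation}\label{j0}
\nn{\Lie_Z^Ij[F^0]}_a\lesssim|q|\tp^{-c},\qquad|I|\leq k .
\end{equation}

\section{Local $L^2$ Estimates}
In Sections 3.1 and 3.2, $g$ is any metric with a time function $t$, and the scalar equation
is $\Box\phi=\mathsf c\phi$ with $\mathsf c$ real. We write $V=D\phi$ and $\Phi=(\phi,V,F)$.
The relevant null forms are
\[
\mathsf N=\big(F_{\alpha\beta}V^\beta,\ F\wedge V,\ V\wedge\overline V\big).
\]

\subsection{The Differentiated Energy Identity}
Let $n$ be the future unit normal of the slices, $\theta_{il}=g(\nabla_in,e_l)$ their second
fundamental form, and $\mathfrak a=\nabla_nn$. Latin indices refer to an orthonormal frame of
the slice. In this subsection $D_i$ and $D_n$ are projected onto the slice. Let
$E_i=F(n,e_i)$, and let $B$ be the magnetic field. Given a function $\kappa$, put
\[
W=V(n)+\kappa\phi,\qquad\Psi=(W,V_i,E_i,B_i),\qquad X_l=D_l\Psi .
\]
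The equations become
\begin{equation}\label{sys}
\begin{aligned}
D_nW&=D^iV_i-(\tr\theta-\kappa)W+\cdots,\\
D_nV_i&=D_iW-\theta_{il}V^l-\kappa V_i+iE_i\phi+\cdots,\\
D_nE_i&=-(\operatorname{curl}B)_i+\theta_{il}E^l-(\tr\theta)E_i
+\Im(\phi\overline{V_i})+\cdots,\\
D_nB_i&=(\operatorname{curl}E)_i+\theta_{il}B^l-(\tr\theta)B_i+\cdots.
\end{aligned}
\end{equation}
The dots stand for terms linear in $\mathfrak a\otimes\Psi$ and in $\phi$. We abbreviate the
displayed linear terms by $\mathsf A^iD_i\Psi+\mathsf B\Psi$. The matrices $\mathsf A^i$ are
symmetric and parallel.

\begin{Lemma}\label{ident}
Suppose that $g$, $\kappa$ and $\mathsf c$ are bounded in $C^4$, $C^2$ and $C^1$ respectively,
in charts where $g$ is uniformly Lorentzian and $dt$ uniformly timelike. Define
\begin{align*}
\mathcal P&=\tfrac12|X|^2n-\tfrac12\textstyle\sum_l\langle\mathsf A^iX_l,X_l\rangle e_i
+2E^i\,\Im(V^l\overline{V_i})\,e_l,\\
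\mathfrak q(X)&=\textstyle\sum_l\langle(\mathsf B+\tfrac12\tr\theta)X_l,X_l\rangle
-\theta^{il}\langle X_i,X_l\rangle .
\end{align*}
Then
\begin{equation}\label{divP}
\dv\mathcal P\leq\mathfrak q(X)+C\Big(|\mathfrak a||X|^2
+|X|\big(|\mathsf N|+(1+|\phi|)|\Phi|\big)+|\Phi|^3\Big).
\end{equation}
If $\theta=\kappa\Pi$, with $\kappa\geq0$ and $\Pi$ an orthogonal projection of rank two, then
$\mathfrak q\leq0$.
\end{Lemma}
\begin{proof}
Apply $D_l$ to \eqref{sys}. Up to bounded curvature terms,
\[
[D_n,D_l]=-\theta_l{}^iD_i+\mathfrak a_lD_n+iE_l,\qquad[D_l,D_i]=iF_{li},
\]
where the terms containing $F$ act only on $W$ and $V$. The linear terms give
$\mathfrak q(X)$ and errors allowed in \eqref{divP}. Up to $O(|\phi||\Phi|)$, the nonlinear
terms in the equations for $D_lW$, $D_lV_i$ and $D_lE_i$ are
\[
iF_{l\beta}V^\beta,\qquad
i(F\wedge V)(n,e_l,e_i)+2iE_iV_l+i\phi\nabla_lE_i,\qquad
\Im(V_l\overline{V_i})+\Im(\phi\overline{D_lV_i}).
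\]
After pairing with $X_l$, the two terms containing $\phi$ cancel. All other terms are null
forms except $2iE_iV_l$. Its contribution is
\[
-2E^i\Im(V^l\overline{D_lV_i})=-2\nabla_l\big(E^i\Im(V^l\overline{V_i})\big)
+2\nabla_lE^i\,\Im(V^l\overline{V_i})+2\Im\big(D_lV^l\,\overline{E^iV_i}\big).
\]
The first term on the right is cancelled, up to $O(|\Phi|^3)$, by the cubic part of
$\mathcal P$. The other two are $O(|X||\mathsf N|)$, because $E^iV_i=n^\alpha
F_{\alpha\beta}V^\beta$.

If $\theta=\kappa\Pi$, then $\mathsf B+\frac12\tr\theta$ equals $0$ on $W$, $-\kappa\Pi$ on $V$,
and $-\kappa(1-\Pi)$ on $E$ and $B$. Also $\theta\geq0$. Hence $\mathfrak q\leq0$.
\end{proof}

\subsection{The Null Form Estimate}
\begin{Proposition}\label{local}
There is an $\varepsilon_0>0$ with the following property. Suppose
$\|g-m\|_{C^4(\R^{1+3})}\leq\varepsilon_0$ and $\|\mathsf c\|_{C^1}\leq1$. Let $\Phi$ be a smooth
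solution on $\cK=\{0\leq t\leq t_1,\ |x|\leq4-2t\}$, where $t_1\leq1$, and let $\cK_t$ be the
slices of $\cK$. Take $\kappa=0$, and put
\[
\mathsf e_0=\int_{\cK_0}|\Phi|^2,\qquad \mathsf e_1=\int_{\cK_0}|\Phi|^2+|X|^2 .
\]
If $\mathsf e_0\leq\varepsilon_0$, then, with absolute constants,
\[
\sup_t\int_{\cK_t}|\Phi|^2\lesssim\mathsf e_0,\qquad
\sup_t\int_{\cK_t}|X|^2\lesssim\mathsf e_1,\qquad
\int_0^{t_1}\|\mathsf N\|_{L^2(\cK_t)}\,dt\lesssim(\mathsf e_0\mathsf e_1)^{1/2}.
\]
\end{Proposition}
\begin{proof}
Given a null direction $\ell=n+\nu$, complete $\nu$ to a spatial orthonormal frame
$\nu,e_1,e_2$ and put $\underline\ell=n-\nu$. In this proof $|\Phi|_\cT$ is the size of
\[
\phi,\quad V(\ell),\quad V(e_A),\quad F(\ell,e_A),\quad F(\ell,\underline\ell),\quad F(e_1,e_2).
\]
We define $|X|_\cT$ in the same way, regarding each $X_l$ as a one-form and a two-form. Let
$\cC_p$ be the past light cone of $p\in\cK$, cut off at $t=0$. On it put $r=t(p)-t$. Its measure
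is comparable to $r^2dr\,d\omega$. Define the finite quantity
\[
M^2=\sup_t\int_{\cK_t}(|\Phi|^2+|X|^2)+\sup_p\int_{\cC_p}|X|_\cT^2 .
\]

\emph{Step 1: bounds on cones.} By \eqref{divQ}, the nonlinear terms cancel in the divergence
of $(Q[\phi]+Q[F])(n,\cdot)$. Add the term $\frac12|\phi|^2$ to this energy density. The
energy inequality then bounds the following by $C\mathsf e_0$: the integral of $|\Phi|^2$ over
each $\cK_t$ and over the lateral boundary of $\cK$, and the integral of $|\Phi|_\cT^2$ over the
part in $\cK$ of any past or future light cone with vertex in $\cK$. The trace inequality
\eqref{trace}, applied on each slice, gives
\begin{equation}\label{L4}
\|\phi\|_{L^4(\cC_p)}\lesssim\mathsf e_0^{1/2},\qquad\|\Phi\|_{L^4(\cC_p)}\lesssim M,
\end{equation}
and the same bounds on the lateral boundary.

Next we claim that, for spacetime covariant derivatives,
\begin{equation}\label{tang}
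|D_\ell\Phi|+\textstyle\sum_A|D_AV|\lesssim|X|_\cT+(1+|\phi|)|\Phi| .
\end{equation}
The relation $D_\alpha V_\beta-D_\beta V_\alpha=iF_{\alpha\beta}\phi$ controls $D_\ell V$ and $D_AV$
on spatial vectors. For the normal components use
\[
D_AV(n)=D_AV(\ell)-D_AV(\nu),\qquad
D_\ell V(n)=D_\nu V(\ell)+\textstyle\sum_AD_AV(e_A)-\mathsf c\phi .
\]
The null Maxwell equations express $\nabla_\ell F(\underline\ell,e_A)$,
$\nabla_{\underline\ell}F(\ell,e_A)$, $\nabla_\ell F(\ell,\underline\ell)$ and
$\nabla_\ell F(e_1,e_2)$ through $J$ and the $\cT$ components of $\nabla_BF$. Since
$\ell=\underline\ell+2\nu$, they also control $\nabla_\ell F(\ell,e_A)$. This proves
\eqref{tang}.

Let $D_{\tan}$ denote derivatives tangent to the cone. Combining \eqref{L4}, \eqref{tang} and
the Hardy inequality \eqref{coneHardy}, we get
\begin{equation}\label{cone}
\|D_{\tan}V\|_{L^2(\cC_p)}+\|\Phi/r\|_{L^2(\cC_p)}\lesssim M .
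\end{equation}
Here the boundary term in \eqref{coneHardy} is bounded by \eqref{trace} on $\cK_0$.

\emph{Step 2: a representation of $V$.} Fix $p$ in the interior of $\cK$, and put $t_p=t(p)$.
Take normal coordinates $x^\alpha$ at $p$, and set $\Gamma=m_{\alpha\beta}x^\alpha x^\beta$ and
$\mathsf U=|\det g|^{-1/4}$. Let $\delta_-(\Gamma)$ be the part of $\delta(\Gamma)$ on the past
cone; it is a measure comparable to $r^{-1}$ times that of $\cC_p$. We use Hadamard's identity
\cite[Chapter 4]{Fr}:
\begin{equation}\label{Had}
\Box_g\big(\mathsf U\delta_-(\Gamma)\big)=-2\pi\delta_p+(\Box_g\mathsf U)\,\delta_-(\Gamma).
\end{equation}
The $C^4$ bound on $g$ bounds $\mathsf U$ in $C^2$.

Trivialize the tangent bundle and the line bundle by parallel transport along the geodesics
from $p$. Call the resulting frame $f_\mu$, and write $D=\partial+\fA$ on the components
$V_\mu=V(f_\mu)$. Then $x^\alpha\fA_\alpha=0$, and
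$\fA_\alpha(x)=\int_0^1y\,x^\beta\mathcal R_{\beta\alpha}(yx)\,dy$, where $\mathcal R$ is the sum
of the Riemann curvature and $iF$. On $\cC_p$ this involves only $F(\ell,\cdot)$. Hardy's
inequality for averages therefore gives
\begin{equation}\label{Abd}
\|\fA/r\|_{L^2(\cC_p)}\lesssim1+\mathsf e_0^{1/2}\lesssim1 .
\end{equation}
For a section $w$ we have $\Box_gw=D^\alpha D_\alpha w-\fA^\alpha D_\alpha w-\dv(\fA w)$. The
vector $\fA^\alpha$ is tangent to the level sets of $\Gamma$. Moreover,
\[
D^\alpha D_\alpha V_\mu=2iF_{\alpha\mu}V^\alpha-iJ_\mu\phi+\mathrm{Ric}_\mu{}^\alpha V_\alpha
+D_\mu(\mathsf c\phi)=O\big(|\Phi|_\cT|\Phi|+(1+|\phi|^2)|\Phi|\big).
\]

Let $\chi_p$ be a smooth function of $t/t_p$, equal to $0$ for $t\leq t_p/3$ and to $1$ for
$t\geq2t_p/3$. Test \eqref{Had} against $\chi_pV$. Integrate the term $\dv(\fA\chi_pV)$ by parts.
No derivative falls on $\delta_-(\Gamma)$, because $\fA^\alpha\partial_\alpha\Gamma=0$. We obtain
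\[
V_\mu(p)=\int_{\cC_p}\vartheta\,(D_nV)(f_\mu)+\mathrm{Err}.
\]
Here $\vartheta$ is supported in $t_p/3\leq t\leq2t_p/3$, with $|\vartheta|\lesssim t_p^{-2}$ and
tangential derivatives $O(t_p^{-3})$. The error satisfies
\[
|\mathrm{Err}|\lesssim\int_{\cC_p}\frac1r\Big(|\Phi|_\cT|\Phi|+(1+|\phi|^2)|\Phi|
+|\fA||D_{\tan}V|+\frac{|\fA||V|}r+\frac{|V|}{t_p^2}\Big)\lesssim t_p^{-1/2}M .
\]
The last step uses Cauchy-Schwarz, \eqref{L4}, \eqref{cone}, \eqref{Abd} and
$|\cC_p|\approx t_p^3$.

Now parametrize the generators affinely, with tangent $\ell$ normalized at $p$. The components
$\ell_\mu=g(\ell,f_\mu)$ are constant along each generator. Write
\[
(D_nV)(f_\mu)=(D_{f_\mu}V)(n)+iF(n,f_\mu)\phi,\qquad
f_\mu=\frac{\ell_\mu}{g(n,\ell)}\,n+Y_\mu .
\]
The field $Y_\mu$ is tangent to the cone, and its tangential derivatives are $O(t_p^{-1})$ on
the support of $\vartheta$. Integrate by parts along $Y_\mu$. The terms containing $Y_\mu$ and
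$F$ are then bounded by
\[
\int_{\cC_p}\big(t_p^{-3}|V|+t_p^{-2}|\fA||V|+t_p^{-2}|F||\phi|\big)\lesssim t_p^{-1/2}M .
\]
Finally, the wave equation gives $|(D_nV)(n)|\lesssim\Xi:=|X|+|\Phi|$. We have shown that
\begin{equation}\label{rep}
V_\mu(p)=\int_{S^2}\ell_\mu(\omega)\Theta(p,\omega)\,d\omega+O(t_p^{-1/2}M),\qquad
|\Theta|\lesssim\int_{t_p/3}^{2t_p/3}\Xi(t',y)\,dt' ,
\end{equation}
where $(t',y)$ is the point at time $t'$ on the generator with direction $\omega$.

\emph{Step 3: the bilinear bound.} Insert \eqref{rep} for one factor $V$ in $\mathsf N$. Each of
$F_{\alpha\beta}\ell^\beta$, $F\wedge\ell$ and $\ell\wedge\overline V$ is bounded by
$|\Phi|_\cT$, taken for the direction $\omega$. Thus
$|\mathsf N(p)|\lesssim t_p^{-1/2}M|\Phi(p)|+\mathsf I(p)$, where
\[
\mathsf I(p)^2=t_p\int_{t_p/3}^{2t_p/3}\int_{S^2}|\Phi(p)|_\cT^2\,\Xi(t',y)^2\,d\omega\,dt' .
\]
The first term is $O(\mathsf e_0^{1/2}M)$ in $L^1_tL^2_x$.

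For fixed $t_p$ and $t'$, the null geodesic flow maps $(x(p),\omega)$ to the position and
direction $(y,\omega')$ at time $t'$. Its Jacobian is comparable to one. For fixed $(t',y)$,
the variables $(t_p,\omega')$ parametrize the future cone of $(t',y)$. The measure of this cone
is comparable to $t_p^2\,dt_p\,d\omega'$ in the range $\frac32t'\leq t_p\leq3t'$. The flux bound
of Step 1 gives
\[
\int_0^{t_1}t^{1/2}\|\mathsf I\|_{L^2(\cK_t)}^2dt\lesssim
\int_0^{t_1}t'^{-1/2}\int_{\cK_{t'}}\Xi^2
\Big(\iint|\Phi|_\cT^2\,t_p^2\,dt_p\,d\omega'\Big)dy\,dt'\lesssim\mathsf e_0M^2 .
\]
By Cauchy-Schwarz in $t$,
\begin{equation}\label{bil}
\int_0^{t_1}\|\mathsf N\|_{L^2(\cK_t)}\,dt\lesssim\mathsf e_0^{1/2}M .
\end{equation}

\emph{Step 4: the bound for $M$.} Integrate \eqref{divP} over $\cK\cap\{t\leq t'\}$ and over the
past of $p$. The quadratic part of $\mathcal P$ has nonnegative flux through the lateral
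boundary, and flux comparable to $|X|_\cT^2$ through $\cC_p$. The cubic part has no flux through
the slices. It is $O(|\Phi|_\cT|\Phi|^2)$ on $\cC_p$ and $O(|\Phi|^3)$ on the lateral boundary.
So its flux is $O(\mathsf e_0^{1/2}M^2)$ by Step 1. On a slice, Sobolev's inequality gives
\begin{equation}\label{cubic}
\int|X||\phi||\Phi|+|\Phi|^3\lesssim\|X\|_2\|\phi\|_6\|\Phi\|_3+\|\Phi\|_2\|\Phi\|_4^2
\lesssim\mathsf e_0^{1/2}M^2 .
\end{equation}
Gronwall's inequality and \eqref{bil} now yield
$M^2\lesssim\mathsf e_1+\mathsf e_0^{1/2}M^2$. For small $\varepsilon_0$ this gives
$M^2\lesssim\mathsf e_1$.
\end{proof}

\subsection{Global Existence and Finite Slabs}
We return to the metric of Theorem \ref{Main}.

\begin{Proposition}\label{finite}
The solution is global and smooth. For each $\lambda$ and each $T'\geq T_\lambda$,
\[
\sup_{T_\lambda\leq T\leq T'}\|\cW_k^{a_0}\|_{L^2(\Sigma_T,\mu)}
+\sup_{\hatt\leq T'}\cW_{k-2}^{a_0}\lesssim_{T'}\cN .
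\]
\end{Proposition}
\begin{proof}
We recall the classical local theory. On a ball in a time slice, the Coulomb gauge bounds $A$
in $H^{j+1}$ by $F$ in $H^j$. Continued in the Lorenz gauge, \eqref{MKG} is a semilinear wave
system whose nonlinear terms have the form $A\partial\phi$, $\phi\partial\phi$ or are cubic. By
the energy inequality and $H^2\cdot H^1\subset H^1$, it is locally well posed in
$H^2\times H^1$, and higher norms propagate linearly during the time of existence. Local
solutions patch together up to gauge. So it suffices to bound $\Phi$ in $H^1$, uniformly on
unit balls.

On a slab $[0,t_0]\times\R^3$ the metric is uniformly Lorentzian and bounded in $C^{k+2}$. The
energy inequality bounds $\Phi$ in $L^2$ on unit balls. Make a linear change of coordinates
which normalizes $g$ at a point and preserves the slices. Then dilate by a small factor
$\delta_0$, under which $\phi$ is multiplied by $\delta_0$. The new metric satisfies the
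hypothesis of Proposition \ref{local}, and
\[
\mathsf e_0\lesssim\delta_0\big(\|F\|_2^2+\|D\phi\|_2^2+\|\phi\|_6^2\big),
\]
with norms over a unit ball. Thus Proposition \ref{local} propagates the $H^1$ bound with a
fixed time step. The solution is global, and $\|\Phi\|_{H^k}\lesssim\cN$ on compact parts of
the time slices, uniformly on compact sets.

Outside a compact set, $\{\hatt\leq T'\}$ lies in $\{r-t\geq cr\}$, where $\tm\approx\tp$. Take
a large dyadic number $\varrho$. Dilate to unit size the part of this region where
$r\approx\varrho$, together with its causal past. In the dilated region the metric tends to $m$
in $C^{k+2}$, and $F^0$ is a fixed Coulomb field. The triple $(\phi,D\phi,F^1)$ solves a
symmetric hyperbolic system with bounded coefficients and quadratic nonlinearity. Its source
$j[F^0]$ is $O(|q|\varrho^{-\beta})$ in $H^k$. Its data have size
$\varrho^{1/2-s_0}\cN_\varrho$ in the covariant $H^k$ norm, where
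$\sum\cN_\varrho^2\lesssim\cN^2$. Since $k\geq2$, the space $H^k$ is an algebra. For large
$\varrho$ the $H^k$ energy inequality therefore keeps the norm of size
\[
O\big(\varrho^{1/2-s_0}\cN_\varrho+|q|\varrho^{-\beta}\big)
\]
for the bounded time required. After multiplication by $\varrho^{a_0}$, this is square summable
by \eqref{exps}.

In both regions, time derivatives are recovered from the equations. The energy inequality also
bounds the flux through the uniformly spacelike surfaces $\Sigma_T$. The pointwise bound
follows from $H^2\subset L^\infty$.
\end{proof}

This proposition justifies all applications of the divergence theorem to unbounded regions
below.

\section{Weighted $L^2$ Estimates for $F$ and $\phi$}
\subsection{The Fractional Morawetz Estimate}
Let $0<a\leq a_0$ and $f(y)=\langle y\rangle^{1+2a}$. Define
\[
K=f(v)\partial_v+f(u)\partial_u=\tfrac12(w_+\hat L+w_-\hat\uL),\qquad
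w_+=\frac{f(v)}{b(v)},\quad w_-=\frac{f(u)}{b(u)},\qquad\zeta=\frac{K(r)}r .
\]
Thus $w_\pm\approx\tau_\pm^{2a}$, while $K$ and $\zeta$ do not depend on $\lambda$. For a
function $\psi$ and a closed two-form $G$, let
\[
P_\alpha=(Q[\psi]+Q[G])_{\alpha\beta}K^\beta+\zeta\,\Re(\overline\psi D_\alpha\psi)
-\tfrac12(\partial_\alpha\zeta)|\psi|^2 .
\]
Put $\xi=\Lambda r^{-1}D(r\psi)$, and let hats denote the components of $G$ in the frame
$\hat L,\hat\uL,\hat e_A$. The model energy is
\begin{multline*}
\cE(T)=\frac14\int_{\Sigma_T}\Big(w_+\big(|\xi(\hat L)|^2+|\hat\alpha|^2\big)
+w_-\big(|\xi(\hat\uL)|^2+|\hat\ual|^2\big)\\
+(w_++w_-)\big(\textstyle\sum_A|\xi(\hat e_A)|^2+\hat\rho^2+\hat\sigma^2\big)\Big)
d\mathrm{vol}_{\hat m}.
\end{multline*}

\begin{Lemma}\label{Mor}
Write $\cW=\cW^a[\psi]+\cW^a[G]$, and suppose $\cW\in L^2(\Sigma_T,\mu)$, with $T\geq T_\lambda$.
Then $\cE(T)\approx\int_{\Sigma_T}\cW^2d\mu$, and the flux of $P$ through $\Sigma_T$ is
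$(1+O(e^{-cT}))\cE(T)$. Moreover,
\begin{equation}\label{divMor}
\tm\tp^3\dv P\geq\tm\tp^3\big(F(K,J[\psi])-G(K,j[G])\big)
-C\big(\tp^{-c}\cW+\nn{\Box\psi}_a\big)\cW ,
\end{equation}
where the currents are regarded as vectors. For any two-form $G'$ and current $j$,
\begin{equation}\label{pair}
\tm\tp^3|G'(K,j)|\lesssim\cW^a[G']\,\nn j_a,\qquad
\nn{J[\psi]}_a\lesssim(\tp\tm)^{1/2}|\psi|\,\cW^a[\psi].
\end{equation}
\end{Lemma}
\begin{proof}
First take $g=m$. We have
\[
\Lie_Km=2\zeta m-(f'(u)+f'(v)-2\zeta)\,du\,dv ,
\]
and $\zeta=(f(v)-f(u))/2r$ solves the wave equation. By \eqref{divQ},
\begin{multline*}
\dv P=\big(\zeta-\tfrac12(f'(u)+f'(v))\big)\big(|\slashed D\psi|^2+\rho^2+\sigma^2\big)\\
+\Re\big(\Box\psi\,\overline{r^{-1}D_K(r\psi)}\big)+F(K,J[\psi])-G(K,j[G]).
\end{multline*}
The first term is nonnegative by Lemma \ref{convex}. For the second,
$\tp|r^{-1}D_K(r\psi)|\lesssim\tp^a\cW$. This gives \eqref{divMor} for $m$.

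With $\varpi=d\log r$, a direct calculation shows that the scalar part of $P$ equals
\[
r^{-2}Q[r\psi]_{\alpha\beta}K^\beta
-\tfrac12\nabla^\beta\big((\varpi_\alpha K_\beta-K_\alpha\varpi_\beta)|\psi|^2\big).
\]
The last term has zero total flux, since it is the divergence of a two-form which is $O(1/r)$
at the axis. So the flux of $P$ is $\cE(T)$.

Apply Lemma \ref{Hardy} to $|r\psi|$ along each ray in $\Sigma_T$. This shows that $\cE(T)$
controls $\int(1+\hr^{-2})\tm^{2a}|r\psi|^2d\hr\,d\omega$. As
$d\mu\approx\min(1,\hr^2)\,d\hr\,d\omega$, we conclude that $\cE(T)\approx\int\cW^2d\mu$.

In the charts of Lemma \ref{bddgeom}, $K$, $\zeta$ and their derivatives are $O(\tp^{2a})$. By
\eqref{hsmall}, passing from $m$ to $g$ changes the flux density and the geometric terms in
$\tm\tp^3\dv P$ by $O(\tp^{2a-\beta})(\cB[\psi]+\cB[G])^2$. This is $O(\tp^{-c}\cW^2)$, because
$2a<\beta$.

For \eqref{pair}, note that the $m$-contraction of $G'(\hat L,\cdot)$ with $j$ involves only $\cT$
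components of both factors. The remaining terms have weight
$\tm^{2a}+\tp^{2a-\beta}\lesssim\tm^{2a}$. For the second bound use
$J[\psi]=\Im(\psi\,\overline{r^{-1}D(r\psi)})$.
\end{proof}

\subsection{The Undifferentiated Fields}
\begin{Proposition}\label{zero}
Let $\cE$ be the model energy of $(\phi,F^1)$ with $a=a_0$. For every $\lambda$,
\[
\sup_{T\geq T_\lambda}\|\cW_0^{a_0}\|_{L^2(\Sigma_T,\mu)}\lesssim\cN .
\]
Moreover $\cE(T)\leq(C_0+O_\lambda(e^{-cT}))\cN^2$ for $T\geq T_\lambda$, where $C_0$ does not
depend on $\lambda$.
\end{Proposition}
\begin{proof}
Take $\psi=\phi$ and $G=F^1$ in \eqref{divMor}. Since $j[F^1]=J-j[F^0]$,
\[
F(K,J)-F^1(K,j[F^1])=F^0(K,J)+F^1(K,j[F^0]).
\]
By \eqref{pair}, \eqref{charge}, \eqref{j0} and $p_0\lesssim\cB_0$,
\begin{equation}\label{err0}
\tm\tp^3\dv P\geq-C\big(e^{-c\hatt}\cW_0^{a_0}+|q|\tp^{-c}\big)\cW_0^{a_0}.
\end{equation}
The flux of $P$ decreases where $\dv P\geq0$, and $\|\tp^{-c}\|_{L^2(\Sigma_T,\mu)}\lesssim
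e^{-cT}$. Gronwall's inequality and Proposition \ref{finite} give the first claim.

Now use \eqref{err0} and the first claim with $\lambda=1$. They show that the negative part of
$\dv P$ has integral $O(\cN^2)$ over the future of the initial slice $\Sigma_{T_1}$ of that
foliation. For any $\lambda$ and large $T$, the slice $\Sigma_T$ of the $\lambda$ foliation lies
in this region. The current $P$ does not depend on $\lambda$. So its flux through $\Sigma_T$ is
at most $C_0\cN^2$, and Lemma \ref{Mor} completes the proof.
\end{proof}

On a shell $\Sh$, \eqref{iZ} gives
$\|\tp\phi\|_{H^1}\lesssim\tz^{-1/2}\tp^{-a_0}\cN$. The radial derivative of $\tp|\phi|$ is
bounded by $\cB_0$. The anisotropic inequality \eqref{aniso} therefore yields
\begin{equation}\label{L6}
\|\hat\phi\|_{L^6(\Sh,\,d\mathrm{vol}_{\hat m})}\approx\tz^{1/3}\|\tp\phi\|_{L^6(\Sh,\mu)}
\lesssim\tp^{-2a_0/3}\cN .
\end{equation}

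\section{$L^2$ Estimates for First Derivatives}
Let $\hat\Phi=(\hat\phi,D\hat\phi,F)$, with norms taken in the rescaled metric. Let $X$ be as in
Section 3.1 for the metric $\hat g$, the time function $\hatt$, and the function $\kappa$ of
Lemma \ref{bddgeom}.

\begin{Proposition}\label{slow}
For every $\eta>0$ there is a $\lambda$ such that, on every shell $\Sh\subset\Sigma_T$ with
$T\geq T_\lambda$,
\[
\|\hat\Phi\|_{L^2(\Sh,\,d\mathrm{vol}_{\hat m})}+\|X\|_{L^2(\Sh,\,d\mathrm{vol}_{\hat m})}
\lesssim\tp^\eta\cN .
\]
\end{Proposition}
\begin{proof}
\emph{Step 1: the local energy is small.} By \eqref{bprop}, $w_-\geq\frac12\lambda^{2a_0}$ when
$a=a_0$. So Proposition \ref{zero} gives
\[
\int_{\Sigma_T}\big(|\hat\ual[F^1]|^2+|\xi(\hat\uL)|^2\big)\,d\mathrm{vol}_{\hat m}
\leq8\lambda^{-2a_0}\big(C_0+O_\lambda(e^{-cT})\big)\cN^2 .
\]
On a unit ball of $\Sigma_T$, every other contribution to $\int|\hat\Phi|^2$ is
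$O_\lambda(e^{-cT})$. For the good components of $F^1$ and $\xi$, and for all components of
$F^1$ and $D\hat\phi$ in $\{\hr\leq3\}$, this follows from the weight $\tp^{a_0}$ in Proposition
\ref{zero}. For $\hat\phi$ it follows from \eqref{L6}, and
$D\hat\phi=\xi+O(|\hat\phi|)$ in $\{\hr\geq1\}$. For $F^0$ it follows from
$|F^0|_*\lesssim|q|e^{-2T}$.

Let $\eta'>0$ be small. Choose $\lambda$, and then $T_\lambda$, so that for $T\geq T_\lambda$
\begin{equation}\label{smallE}
\int_{\text{unit ball}}|\hat\Phi|^2\leq\eta'^2,\qquad\|\hat g-\hat m\|_{C^4}\leq\eta' ,
\end{equation}
in the charts of Lemma \ref{bddgeom}.

\emph{Step 2: one time step.} In this step $C$ is independent of $\lambda$ and $\eta'$. Define
\[
H(T)=\int_{\Sigma_T}e^{-\eta'\langle\hr\rangle}|X|^2,\qquad
H_0=\sup_{T\geq T_\lambda}\int_{\Sigma_T}e^{-\eta'\langle\hr\rangle}|\hat\Phi|^2 .
\]
The field $F^0$ contributes $O(q^2)$ to each shell. Hence Propositions \ref{finite} and
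\ref{zero} give $H(T_\lambda)+H_0\lesssim_{\lambda,\eta'}\cN^2$.

By Lemma \ref{bddgeom} and \eqref{smallE}, there is a $\delta_0>0$, independent of $\lambda$,
with the following property. The slab $\{T\leq\hatt\leq T+\delta_0\}$ is covered, with bounded
overlap, by regions which after dilation by $\delta_0$ are of the form $\cK$ and satisfy the
hypotheses of Proposition \ref{local}. In each of them $\mathsf e_0\leq C\eta'^2$. The choice of
$\kappa$ changes $X$ only by $O(|\hat\Phi|)$.

Integrate $\dv(e^{-\eta'\langle\hr\rangle}\mathcal P)$ over the slab, using \eqref{divP}. The
second fundamental form of $\hat g$ is $\kappa\Pi+O(\eta')$ with $\kappa\geq0$, and
$\mathfrak a=O(\eta')$. So Lemma \ref{ident} gives
\[
\mathfrak q(X)+C|\mathfrak a||X|^2\leq C\eta'|X|^2 .
\]
Next, $|X||\hat\Phi|\leq\eta'|X|^2+\eta'^{-1}|\hat\Phi|^2$. The derivative of the weight
contributes at most $C\eta'(|X|^2+|\hat\Phi|^3)$. By Proposition \ref{local} and
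\eqref{cubic}, the integral over $\cK$ of
\[
\eta'|X|^2+|X||\mathsf N|+|X||\hat\phi||\hat\Phi|+|\hat\Phi|^3
\]
is at most $C\eta'\mathsf e_1$. The weight is comparable to a constant on each $\cK$. Summing
over the cover,
\[
H(T')\leq(1+C\eta')H(T)+C\eta'^{-1}H_0,\qquad T\leq T'\leq T+\delta_0 .
\]

\emph{Step 3: iteration.} It follows that $H(T)\lesssim_{\lambda,\eta'}e^{C\eta'T/\delta_0}\cN^2$.
Since $\tp\approx e^{T+\hr}$, the square of the norm in the statement is
$O(\tp^{C'\eta'}\cN^2)$, with $C'$ independent of $\lambda$ and $\eta'$. Take
$\eta'\leq2\eta/C'$.
\end{proof}

From now on we fix
\[
\eta=\tfrac14(a_0-a_1),
\]
and the corresponding $\lambda$. We need two consequences of the proposition. Let $H^1_r$ be
the norm defined in Section 9, which on the shells with $n\geq1$ involves only the radial
derivative. Then
\begin{equation}\label{twofacts}
\|\cB_0\|_{H^1_r(\Sh)}\lesssim\tp^\eta,\qquad p_0\lesssim\tp^{-a_0/3+\eta/2}.
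\end{equation}
Here and below, a Sobolev norm of $\cB_j$, $\cG_j$ or $\cW_j^a$ means the sum of the norms of
the moduli of its components.

The first bound restates Proposition \ref{slow}, after subtracting $F^0$ and using
$d\mu=\tz\,d\mathrm{vol}_{\hat m}$. For the second, on a unit ball for $\hat m$,
\[
\|\hat\phi\|_\infty^2\lesssim\|\hat\phi\|_6\big(\|\hat\phi\|_6+\|D\hat\phi\|_6\big)
\lesssim\tp^{-2a_0/3+\eta}
\]
by \eqref{L6} and Proposition \ref{slow}.

\section{$L^p$ and $L^\infty$ Estimates}
Fix a shell $\Sh\subset\Sigma_T$ with $T\geq T_\lambda$, and put
$x_j=\|\cW_j^{a_j}\|_{L^2(\Sh,\mu)}$. We know that $x_0\lesssim\cN$.

\begin{Lemma}\label{Sob}
Let $1\leq j\leq k$. If $j\geq2$, assume $x_1\lesssim1$. Then
\[
\|\cW_{j-1}^{a_j}\|_{H^1(\Sh)}\lesssim x_j .
\]
If $x_1+x_k\lesssim1$, then $\sup_\Sh\cW_{k-2}^{a_k}\lesssim x_k$.
\end{Lemma}
\begin{proof}
We use \eqref{Zw} and Kato's inequality. For the Maxwell components and for $\tp|\phi_I|$, the
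first claim is immediate. For the components of $D\phi_I$, we must also bound
$\cW^{a_j}[F]\,\tp|\phi_I|$ in $L^2$, where $|I|\leq j-1$. The part coming from $F^0$ is $O(x_j)$
by \eqref{charge}.

For $F^1$ and $j=1$, apply \eqref{prod} with the factors $\cW^{a_1}[F^1]$ and $\tp|\phi|$. Since
$\|\tp\phi\|_{H^1_r}\lesssim x_0$, this gives $(x_0x_1)^{1/2}(x_1x_0)^{1/2}\lesssim x_1$. For
$j\geq2$ we have
\[
\|\cW^{a_j}[F^1]\|_6\,\|\tp\phi_I\|_3\lesssim x_1x_j\lesssim x_j .
\]

For the last claim use $W^{1,6}\subset L^\infty$, \eqref{Zw}, and
$\|\cW_{k-1}^{a_k}\|_6\lesssim x_k$. Treat the Maxwell components first. The extra term for the
scalar components is then bounded in $L^6$ by the product of an $L^\infty$ norm and an $L^6$
norm.
\end{proof}

\section{The Higher Order Energy Estimate}
\subsection{The Induction}
\begin{Theorem}\label{Energy}
For $0\leq j\leq k$, we have
$\sup_{T\geq T_\lambda}\|\cW_j^{a_j}\|_{L^2(\Sigma_T,\mu)}\lesssim\cN$.
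\end{Theorem}

The proof uses the following pointwise estimate, which is proved in Section 8.

\begin{Lemma}\label{Comm}
Let $1\leq j\leq k$, $|I|\leq j$ and $a=a_j$. On $\Sigma_T$, $T\geq T_\lambda$,
\[
\nn{\Box\phi_I}_a+\nn{j[F_I]}_a+p_j\cW^a[F]\lesssim|q|\tp^{-c}+\mathsf S_j,
\]
where
\begin{multline*}
\mathsf S_j=e^{-cT}\Big(\cW_j^a+\sum_{i+l\leq j-2}\cW_i^a\cB_l\Big)
+\sum_{i+l\leq j-1}\big(\tp^a\cG_i+p_0\cW_i^a\big)\cB_l\\
+\sum_{i+l+l'\leq j-2}\tp^a\cG_i\cB_l\cB_{l'} .
\end{multline*}
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{Energy}]
The case $j=0$ is Proposition \ref{zero}. Suppose the theorem is known below order $j$. We
claim that on every shell
\begin{equation}\label{Sj}
\|\mathsf S_j\|_{L^2(\Sh)}\lesssim e^{-cT}(x_j+x_{j-1}).
\end{equation}
Put $a=a_j$ and $d=a_{j-1}-a_j>0$. For $i\leq j-1$ we have
$\tp^a\cG_i\leq\tp^{-d}\cW_i^{a_{j-1}}$.

Suppose $j=1$, so that $d=4\eta$. By \eqref{prod}, Lemma \ref{Sob} and \eqref{twofacts},
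\begin{align*}
\|\tp^a\cG_0\cB_0\|_2&\lesssim(\tp^{-d}x_0)^{1/2}\,x_1^{1/2}\,x_1^{1/2}\,\tp^{\eta/2}
\lesssim\tp^{-\eta}x_1,\\
\|p_0\cW_0^a\cB_0\|_2&\lesssim\tp^{-a_0/3+\eta}\,x_0^{1/2}x_1 .
\end{align*}
Since $\eta<a_0/4$, this proves \eqref{Sj}. Both bounds are linear in the unknown quantity
$x_1$.

Suppose $j\geq2$. By Lemma \ref{Sob} and the inductive hypothesis,
\begin{gather*}
\|\cW_i^{a_{j-1}}\|_6\lesssim x_{j-1}\lesssim1\quad(i\leq j-2),\qquad
\|\cW_{j-1}^a\|_6\lesssim x_j,\\
\|\tp^a\cG_{j-1}\|_3\lesssim(\tp^{-d}x_{j-1})^{1/2}x_j^{1/2}.
\end{gather*}
The term $\tp^a\cG_{j-1}\cB_0$ is estimated in $L^3\times L^6$, which gives
$\tp^{-d/2}(x_{j-1}x_j)^{1/2}$. Every other product in $\mathsf S_j$ has at most three factors
besides $p_0$, and at most one of them has order $j-1$. We put all these factors in $L^6$. The
decay comes from $e^{-cT}$, from $p_0$, or from the gain $\tp^{-d}$ on a factor $\cG_i$ with
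$i\leq j-2$. This proves \eqref{Sj}.

Apply Lemma \ref{Mor} to $(\phi_I,F_I)$ for all $|I|\leq j$, and let
$y(T)=\|\cW_j^a\|^2_{L^2(\Sigma_T,\mu)}$. Use \eqref{pair} and Lemma \ref{Comm}, and sum the
squares of \eqref{Sj} over the shells. We obtain
\[
y(T)\lesssim y(T_\lambda)+\int_{T_\lambda}^Te^{-cT'}\big(y(T')+\cN^2\big)\,dT' .
\]
Proposition \ref{finite} and Gronwall's inequality finish the induction.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
Global existence is in Proposition \ref{finite}. Theorem \ref{Energy} and Lemma \ref{Sob} give
$\cW_{k-2}^{a_k}\lesssim\cN$ for $\hatt\geq T_\lambda$. Proposition \ref{finite} gives the same
bound for $\hatt\leq T_\lambda$. This is \eqref{Peel}.

Let $k\geq3$ and $a=s-\frac12$. Since $|\slashed D\phi|\lesssim\tp^{-1}\sum_Z|D_Z\phi|$, the bound
for $\slashed D\phi$ in \eqref{Peel2} follows from that for $\phi_I$ with $|I|=1$. Where
$\tz\approx1$, the bounds for $\sigma$ and $\rho[F^1]$ are already in \eqref{Peel}.

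In the outer region we integrate along $L$, starting from the boundary of that region, where
$\tp\approx\tm$. Let $j^m$ be the Minkowski divergence of $F^1$. The null Maxwell equations give
\[
|L(r^2\sigma)|\lesssim r^2|\slashed\nabla\alpha|,\qquad
|L(r^2\rho[F^1])|\lesssim r^2|\slashed\nabla\alpha|+r^2|j^m(L)| .
\]
By \eqref{Peel} for the rotations, $r^2|\slashed\nabla\alpha|\lesssim\cN\tp^{-1-a}$. Similarly
$r^2|J(L)|\lesssim\cN\tp^{-1-a}$. The Minkowski divergence of $F^0$ vanishes on $L$. So by
\eqref{hsmall},
\[
r^2|j^m(L)-J(L)|\lesssim\tp^{-\beta}\tm^{-1}\tz^{1/2}(\cB_1+z)
\lesssim\cN\big(\tp^{-1/2-\beta}\tm^{-1/2-a}+\tp^{-1-\beta}\big).
\]
Integration gives $r^2|\sigma|\lesssim\cN\tm^{-a}$. If $\beta>\frac12$, it gives the same bound for
$r^2\rho[F^1]$. \qed

\section{Commutator Estimates}
It remains to prove Lemma \ref{Comm}. We drop the index $a$ from $\cW$ and $\nn\cdot$. We use
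repeatedly that $\tp^{-\beta}\cB\lesssim\cG$ and $p_0\lesssim e^{-cT}$. By \eqref{iZ}, any term
$p_i\cW_l\cB_{l'}$ with $i+l+l'\leq j-1$ is $O(\mathsf S_j)$. Indeed, for $i=0$ it appears in
$\mathsf S_j$, and for $i\geq1$ it is bounded by $\tp^a\cG_{i-1}\cB_l\cB_{l'}$.

In each nonlinear term below, a factor $\Lie_Z^IF$ is split as $F_I+\Lie_Z^IF^0$. By
\eqref{charge}, the terms containing $F^0$ are bounded by
\[
\tp^az\Big(\cB_{j-1}+\sum_{i+l\leq j-2}\cB_i\cB_l\Big)\lesssim\mathsf S_j .
\]
So we display only the terms containing $F^1$. For example, the last term in Lemma \ref{Comm}
satisfies $p_j\cW[F^1]\lesssim\tp^a\cG_{j-1}\cB_0$.

\subsection{Commutator Estimates for $F$}
Let $c_S=2$, and $c_Z=0$ for the other fields. For the metric $m$ we have
$j[\Lie_ZG]=(\Lie_Z+c_Z)j[G]$. The divergences for $g$ and $m$ differ by a first order operator
whose coefficients are built from $h$ and its first derivatives. Thus \eqref{hsmall} gives
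\begin{equation}\label{jcomm}
\tp\tm\big|j[\Lie_Z^IG]-(\Lie_Z+c_Z)^Ij[G]\big|_*\lesssim
\tp^{-\beta}\sum_{|I'|\leq|I|}|\Lie_Z^{I'}G|_* .
\end{equation}
For $G=F^1$, the right side contributes $\tp^{a-\beta}\cB_j\lesssim e^{-cT}\cW_j$ to
$\nn{j[F_I]}$. In view of \eqref{j0}, it remains to bound $\Lie_Z^IJ$ for $|I|\leq j$.

By \eqref{LieD}, $\Lie_Z^IJ$ is a linear combination of real and imaginary parts of
\[
\phi_{I_1}\overline{D\phi_{I_2}}\quad(|I_1|+|I_2|\leq j),\qquad
\phi_{I_1}\overline{\phi_{I_2}}\,(\Lie_Z^{I_3}F)(Z,\cdot)\quad(|I_1|+|I_2|+|I_3|\leq j-1).
\]
By \eqref{iZ}, a term of the second kind contributes $p_{|I_1|}\cB_{|I_2|}\cW_{|I_3|}$. A term of
the first kind with $|I_1|\geq1$ contributes
\[
\tp^ap_{|I_1|}\cB_{|I_2|}\lesssim\tp^a\cG_{|I_1|-1}\cB_{|I_2|}.
\]
If $I_1$ is empty, write $D\phi_{I_2}=r^{-1}D(r\phi_{I_2})-\phi_{I_2}\,dr/r$ in the outer region.
The contribution is then at most
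$p_0\cW_j+\tp^a\cB_0p_j\lesssim p_0\cW_j+\tp^a\cG_{j-1}\cB_0$. All of these are $O(\mathsf S_j)$.

\subsection{Commutator Estimates for $\phi$}
For a symmetric contravariant tensor density $\fh$, define
\[
\mathsf P_\fh\psi=D_\alpha(\fh^{\alpha\beta}D_\beta\psi),\qquad
\mathsf Q_\fh(G,Z;\psi)=2\fh^{\alpha\beta}G_{Z\alpha}D_\beta\psi
+\partial_\beta(\fh^{\alpha\beta}G_{Z\alpha})\psi .
\]
Put $\mathfrak g=\sqrt{|g|}\,g^{-1}$, so that $\mathsf P_{\mathfrak g}=\sqrt{|g|}\,\Box$. From
\eqref{LieD},
\[
\LieC_Z\mathsf P_\fh\psi=\mathsf P_\fh D_Z\psi+\mathsf P_{\Lie_Z\fh}\psi
+i\mathsf Q_\fh(F,Z;\psi).
\]
Likewise, $\LieC_{Z'}\mathsf Q_\fh(G,Z;\psi)$ is the sum of the four terms in which the derivative
falls on $\fh$, $G$, $Z$ or $\psi$, and of $2i\fh^{\alpha\beta}G_{Z\alpha}F_{Z'\beta}\psi$.

Let $\fh_I=(\Lie_Z-c_Z)^I\mathfrak g$. If $I$ is not empty, then $\fh_I$ and its first
derivatives are $O(\tp^{-\beta})$ relative to $\mathfrak g$, by \eqref{hsmall}. By induction,
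$\sqrt{|g|}\,\Box\phi_I$ is a linear combination of the following terms:
\begin{enumerate}
\item $\mathsf P_{\fh_{I_0}}\phi_{I_1}$, with $|I_0|\geq1$ and $|I_0|+|I_1|\leq j$;
\item $\mathsf Q_{\fh_{I_0}}(\Lie_Z^{I_2}F,Z;\phi_{I_1})$, with $|I_0|+|I_1|+|I_2|\leq j-1$;
\item $\fh_{I_0}^{\alpha\beta}(\Lie_Z^{I_2}F)_{Z\alpha}(\Lie_Z^{I_3}F)_{Z'\beta}\,\phi_{I_1}$,
with $|I_0|+\dots+|I_3|\leq j-2$.
\end{enumerate}
For one-forms $\xi,\xi'$ we have the null form bound
\begin{equation}\label{null}
\tp\tm|g^{\alpha\beta}\xi_\alpha\xi'_\beta|\lesssim|\xi|_{*\cT}|\xi'|_*+|\xi|_*|\xi'|_{*\cT}
+\tp^{-\beta}|\xi|_*|\xi'|_* .
\end{equation}

\emph{Terms of the first type.} Bound the derivative of $D\phi_{I_1}$ by its Lie derivatives,
and use \eqref{LieD}. The contribution to $\nn{\Box\phi_I}$ is at most
$\tp^{a-\beta}(\cB_j+\cB_0\cB_{j-1})\lesssim\mathsf S_j$.

\emph{Terms of the third type.} By \eqref{iZ} and \eqref{null}, they contribute
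$\tp^a\cG_i\cB_l\cB_{l'}$ with $i+l+l'\leq j-2$.

\emph{Terms of the second type.} If $|I_0|\geq1$, at most one more derivative falls on $F$. The
contribution is $\tp^{a-\beta}\cB_i\cB_l$ with $i+l\leq j-1$, which is $O(\mathsf S_j)$.

Suppose that $I_0$ is empty, and put $G=\Lie_Z^{I_2}F$ and $\psi=\phi_{I_1}$. We use the
cancellation observed in \cite{Shu,LS}, in the form
\begin{equation}\label{cancel}
|g|^{-1/2}\mathsf Q_{\mathfrak g}(G,Z;\psi)=2G_{Z\alpha}\,r^{-1}D^\alpha(r\psi)
+G_{\beta\alpha}\,r^2\nabla^\alpha(r^{-2}Z^\beta)\,\psi+j[G](Z)\,\psi .
\end{equation}
Outside the outer region we use the same identity with $r$ replaced by $1$. No cancellation is
needed there, since $\cG=\cB$.

By \eqref{iZ} and \eqref{null}, the first term contributes
$\tp^a(\cG[G]\cB[\psi]+\cB[G]\cG[\psi])$.

In the second term, replacing $g$ by $m$ costs $\tp^{a-\beta}\cB[G]\cB[\psi]$. What remains is a
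constant times $\psi\,G^{\alpha\beta}Y_{\alpha\beta}$, where $Y=r^2d(r^{-2}Z^\flat)$. The Cartesian
components of $Y$ are bounded in the outer region, and
\[
Y(L,e_A)=dZ^\flat(L,e_A)-2r^{-1}Z^\flat(e_A).
\]
This vanishes for $\partial_t$, $S$ and $\Omega_{ij}$. It equals $2(1-t/r)e_A^i$ for
$\Omega_{0i}$, and $-2r^{-1}e_A^i$ for $\partial_i$. So it is always $O(\tz)$, and
\[
|G^{\alpha\beta}Y_{\alpha\beta}|\lesssim|\alpha|+|\rho|+|\sigma|+\tz|\ual|
\lesssim(\tp\tm)^{-1}\tz^{1/2}\cB[G].
\]
The second term therefore contributes $\tp^a\cG[G]\cB[\psi]$.

For the third term use \eqref{jcomm} with $F$ in place of $G$. The error contributes
$\tp^{a-\beta}\cB_{|I_2|}\cB_{|I_1|}$. The fields $Z$ span a Lie algebra, and
$J(Z)=\Im(\phi\overline{D_Z\phi})$. Hence the main part is a combination of terms
\[
\Im(\phi_{I_3}\overline{D_Z\phi_{I_4}})\,\phi_{I_1},\qquad|I_3|+|I_4|\leq|I_2|.
\]
Each of them contributes
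\[
\tp^a\,p_{|I_3|}\,p_{|I_4|+1}\,\cB_{|I_1|}\lesssim p_{|I_3|}\cW_{|I_4|}\cB_{|I_1|}
\lesssim\mathsf S_j .
\]
This completes the proof of Lemma \ref{Comm}. \qed

\section{Appendix: Inequalities}
Kato's inequality $|d|w||\leq|Dw|$ allows us to apply each inequality below to the modulus of a
charged field.

The trace embedding of $\dot H^1(\R^3)$ into $L^4$ of a sphere is scale invariant. So, with a
constant independent of the radius,
\begin{equation}\label{trace}
\|f\|_{L^4(\mathbb S)}\lesssim\|f\|_{H^1(\cK_t)},
\end{equation}
where $\mathbb S$ is $\partial\cK_t$ or a section $\cC_p\cap\cK_t$. After rescaling, these sections
are uniformly close to round spheres. Integration by parts gives
\begin{equation}\label{coneHardy}
\int_0^{r_0}|f|^2dr\leq2r_0|f(r_0)|^2+4\int_0^{r_0}r^2|f'|^2dr .
\end{equation}

On a shell with $n\geq1$, put $\|f\|_{H^1_r}=\|f\|_2+\|\partial_{\hr}f\|_2$. On the central shell,
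put $\|f\|_{H^1_r}=\|f\|_{H^1}$.

\begin{Lemma}
On every shell,
\begin{align}
\|f\|_6&\lesssim\|f\|_{H^1}^{2/3}\|f\|_{H^1_r}^{1/3},\label{aniso}\\
\|f_1f_2\|_2&\lesssim\|f_1\|_2^{1/2}\|f_1\|_{H^1}^{1/2}\|f_2\|_{H^1}^{1/2}
\|f_2\|_{H^1_r}^{1/2}.\label{prod}
\end{align}
\end{Lemma}
\begin{proof}
On the central shell both follow from $H^1\subset L^6$ and H\"older's inequality in
$L^3\times L^6$. On the other shells, \eqref{aniso} follows from
$\|f\|_6\lesssim\prod_i\|\partial_if\|_2^{1/3}$ on $\R^3$, after reflection in $\hr$ and a partition
of unity. Ladyzhenskaya's inequality on $S^2$ gives
$\|f_1\|^2_{L^2_{\hr}L^4_\omega}\lesssim\|f_1\|_2\|f_1\|_{H^1}$. The fundamental theorem of calculus
and \eqref{aniso} give
\[
\|f_2\|_{L^\infty_{\hr}L^4_\omega}^4\lesssim\|f_2\|_6^3\|f_2\|_{H^1_r}
\lesssim\|f_2\|_{H^1}^2\|f_2\|_{H^1_r}^2 .
\]
H\"older's inequality now gives \eqref{prod}.
\end{proof}

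\begin{Lemma}\label{Hardy}
Let $a>0$, $T\geq0$ and $w(y)=e^{a|T-y|}$. If $f(0)=0$ and $wf\in L^2(0,\infty)$, then, uniformly
in $T$,
\[
\int_0^\infty(1+y^{-2})\,w^2|f|^2dy\lesssim_a\int_0^\infty w^2|f'|^2dy .
\]
\end{Lemma}
\begin{proof}
For $y\leq T$ integrate $f'$ from $0$. For $y\geq T$ integrate it from infinity. In both cases
\[
w(y)|f(y)|\leq\int_0^\infty e^{-a|y-y'|}w(y')|f'(y')|\,dy',
\]
and Young's inequality bounds $\|wf\|_2$. On $[0,1]$ the weight is comparable to a constant, so
the classical Hardy inequality bounds the term containing $y^{-2}$.
\end{proof}

\end{document}
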